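\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{The}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem{Pro}[Lem]{Proposition}
\theoremstyle{definition}
\newtheorem{Defi}[Lem]{Definition}
\newtheorem{Exam}[Lem]{Example}
\newtheorem{Rem}[Lem]{Remark}
\newtheorem*{notation}{Notation}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\s{\sigma}
\def\f{\varphi}
\def\fl{\mathfrak f}
\def\Log{\operatorname{Log}}
\def\spn{\operatorname{span}}
\def\diam{\operatorname{diam}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Inner Lipschitz geometry of toric singularities]{Logarithmic Jacobian ideals, toric singularities and inner Lipschitz geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Toric singularities, logarithmic Jacobian ideal, inner metric, bi-Lipschitz classification, fast loops}
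\subjclass[2020]{Primary 14M25; Secondary 32S05, 51F30}

\begin{abstract}
We classify germs of affine toric varieties of any dimension, normal or not, up to inner bi-Lipschitz homeomorphisms which respect the toric boundary. The complete invariant consists of the lattices of the orbits and of a piecewise linear family of filtrations, whose jumps are given by the logarithmic Jacobian ideals. Then, with no condition on the boundary, we determine which toric germs have fast loops, which ones are inner bi-Lipschitz to $\C^d$, and which isolated toric singularities are metrically conical.
\end{abstract}

\maketitle

\section*{Introduction}

The \emph{inner distance} between two points of a germ $(X,0)\subset(\C^n,0)$ is the infimum of the lengths of the paths joining them in $X$. Its bi-Lipschitz class does not depend on the embedding. By Mostowski's work \cite{Mo} this class takes finitely many values in an algebraic family, so one expects a classification by discrete invariants. A first question is to decide when $X$ is \emph{metrically conical}, that is, inner bi-Lipschitz to the cone over its link.

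Curves are always metrically conical. Birbrair and Fernandes found that surfaces need not be, because of \emph{fast loops} \cite{BF}. With Neumann they showed that a cyclic quotient surface singularity is metrically conical only if it is the cone over a rational normal curve \cite{BFN}. Birbrair, Neumann and Pichon classified all normal surface germs, and proved that fast loops are the only obstruction to conicality \cite{BNP}. Cherik has extended the classification to non-isolated surface singularities \cite{Ch}. In dimension at least three, obstructions to conicality are known \cite{BFGO,KM}, but both the classification and the characterization of conical germs are open problems. For toric singularities, the recent paper \cite{BCG} studies the Lipschitz saturation, which is related to the outer distance.

In this paper we study these two problems for toric germs of arbitrary dimension $d$. Let $X$ be parametrized by the monomials with exponents in a finite set $A$. A weight $w$ filters the space of exponents by the subspaces
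\[
L_w(t)=\spn\{a\in A\mid \pr wa\le t\},\qquad t\in\R .
\]
The sum of the first $k$ jumps is the $w$-order of the $k$th \emph{logarithmic Jacobian ideal}. For $k=d$ this ideal describes the Nash modification (see \cite{GT}). The whole sequence of ideals, and the computation of their orders by successive minima, are due to Cobo and Gonz\'alez P\'erez \cite{CG}. The use of such ideals to put the metric in normal form goes back to Hsiang and Pati \cite{HP} (see also \cite{BBGM}).

Our main result is Theorem \ref{th:main}. It states that the map $w\mapsto L_w$, up to reparametrization, together with the lattices of the orbits, is a complete invariant of the inner Lipschitz geometry of the pair $(X,\partial X)$, where $\partial X$ is the complement of the torus. No tameness or equivariance is assumed for the homeomorphisms. To recover the invariant we read $L_w$ from the lengths of the shortest loops in the torus. This forces a bi-Lipschitz map to be a quasi-isometry in logarithmic coordinates, and we pass to a limit.

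The remaining results do not involve the boundary. We prove that $X$ has no fast loops if and only if all the $L_w(t)$ are spanned by faces of the cone generated by $A$, and that $X$ is then metrically conical. For an isolated singularity the converse holds (Theorem \ref{th:conical}). Thus the conicality criterion of \cite{BNP} is valid for isolated toric singularities in all dimensions. In particular, a normal isolated toric singularity is metrically conical if and only if it is the cone over a smooth projective toric variety (Corollary \ref{cor:normal}). We also determine the toric germs which are inner bi-Lipschitz to $\C^d$ (Corollary \ref{cor:regular}). We do not obtain a complete classification under homeomorphisms which ignore the boundary.

Section \ref{sec:metric} introduces the filtrations and the normal form of the metric. Section \ref{sec:class} contains the classification, and Section \ref{sec:loops} deals with fast loops. The two corollaries and some examples are in Section \ref{sec:app}.

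\begin{notation}
$\,$

\noindent $\bullet$ We write $u\lesssim v$ if $u\le Cv$ for a constant $C$ depending only on the germs and maps under consideration, and $u\asymp v$ if $u\lesssim v\lesssim u$.

\noindent $\bullet$ Spans are real linear spans. If a second germ $X'$ is given, the objects attached to it carry a prime.
\end{notation}

\section{The metric of a toric germ}\label{sec:metric}

\subsection{Toric germs}
We refer to \cite{CLS,GT} for toric geometry. Let $M$ be a lattice of rank $d\geq1$, with dual $N$. Let $\Lambda\subset M$ be a finitely generated semigroup containing $0$, such that $\Z\Lambda=M$ and the cone $\s^\vee=\R_{\ge0}\Lambda$ is strictly convex. Its dual cone is $\s\subset N_\R$. The points of $X=\operatorname{Spec}\C[\Lambda]$ are the homomorphisms $m\mapsto x^m$ from $\Lambda$ to $(\C,\cdot)$.

A face $\f$ of $\s^\vee$ defines a lattice, an orbit and an open set:
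\begin{gather*}
M_\f=\Z(\Lambda\cap\f),\qquad O_\f=\operatorname{Hom}(M_\f,\C^*),\\
U_\f=\{x\in X\mid x^m\ne0\text{ for all }m\in\Lambda\cap\f\}.
\end{gather*}
The set $U_\f$ is the union of the orbits of the faces containing $\f$. The torus is $T=\operatorname{Hom}(M,\C^*)$ and the boundary is $\partial X=X\setminus T$. We write a point of $T$ as $x=e^{-w}k$, where $k\in K=\operatorname{Hom}(M,S^1)$ and $w=\Log x\in N_\R$, so that $|x^m|=e^{-\pr wm}$. We identify $H_1(T,\Z)$ with $N$.

Fix $n_\f$ in the relative interior of $\s\cap\f^\perp$. Multiplication by $e^{-sn_\f}$ fixes the monomials with exponent in $\f$ and makes the others tend to $0$ as $s\to\infty$. In the limit we get a deformation retraction $\pi_\f:U_\f\to O_\f$.

\begin{Defi}
A \emph{toric germ} is a germ $(X,0)$ as above, together with a finite set $A\subset\Lambda\setminus\{0\}$ which generates the cone $\s^\vee$. The \emph{length} of a path in $X$ is the length of its image by the finite map
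\[
f:X\to\C^A,\qquad f(x)=(x^a)_{a\in A}.
\]
An \emph{inner equivalence} is a germ of homeomorphism which, as well as its inverse, multiplies lengths by at most a constant.
\end{Defi}

If $A$ generates $\Lambda$, then $f$ is an embedding and we get the usual inner metric. The slightly greater generality will be useful in Section \ref{sec:loops}. Inner equivalences are the same as germs of bi-Lipschitz homeomorphisms for the distances defined by these lengths.

Set $\rho(x)=\max_{a\in A}|x^a|$. The sets $X_\varepsilon=\{\rho<\varepsilon\}$ form a basis of $K$-invariant neighborhoods of $0$. We have $T_\varepsilon:=T\cap X_\varepsilon=\Log^{-1}(W_\varepsilon)$, where $W_\varepsilon$ is convex and $W_\varepsilon+\s\subset W_\varepsilon$. In particular $T_\varepsilon\subset T$ is a homotopy equivalence. The set $W_1$ is the interior of $\s$.

\subsection{Filtrations and logarithmic Jacobian ideals}
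For $w\in N_\R$ let $L_w$ be the filtration of $M_\R$ defined in the Introduction. Denote by $t_1(w)\le\dots\le t_d(w)$ its jumps, counted with multiplicity. A basis $a_1,\dots,a_d$ of $M_\R$ is \emph{adapted} to $w$ if
\[
L_w(t)=\spn\{a_k\mid t_k(w)\le t\}\quad\text{for all }t .
\]
The hyperplanes $(a-b)^\perp$, for $a\ne b$ in $A$, cut $N_\R$ into finitely many closed \emph{chambers}. A chamber orders $A$ by weight. Take successively the first element of $A$ which is independent of those already chosen. This gives a basis which is adapted to every $w$ in the chamber, and $t_k(w)=\pr w{a_k}$.

\begin{Rem}
The logarithmic Jacobian ideal $\mathcal J_k$ of \cite{CG} is generated by the monomials $x^{b_1+\dots+b_k}$, for linearly independent $b_1,\dots,b_k\in A$. If these are ordered by weight then $\pr w{b_j}\ge t_j(w)$. Hence the $w$-order of $\mathcal J_k$ is $t_1(w)+\dots+t_k(w)$.
\end{Rem}

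For $\xi\in N_\R$ put
\[
\|\xi\|_w^2=\sum_{a\in A}e^{-2\pr wa}\pr\xi a^2 .
\]
The square of the speed of a path $\exp(-w(s)+i\theta(s))$ in $T$ is
\begin{equation}\label{eq:speed}
\|\dot w\|_w^2+\|\dot\theta\|_w^2 .
\end{equation}

\begin{Lem}\label{lem:norm}
Fix a finite set of bases of $M_\R$. If one of them, $a_1,\dots,a_d$, is adapted to $w$, then
\[
\|\xi\|_w\asymp\max_k\, e^{-t_k(w)}|\pr\xi{a_k}| ,
\]
uniformly in $w$ and $\xi$.
\end{Lem}

\begin{proof}
Each $a\in A$ is a linear combination of the $a_k$ with $t_k(w)\le\pr wa$. Each $a_k$ is a linear combination of independent elements of $A$ of weight at most $t_k(w)$. Only finitely many coefficients occur in these expressions.
\end{proof}

We encode the filtration by finitely many functions. For $n\in N\setminus\{0\}$ set
\[
F_w(n)=\min\{\pr wa\mid a\in A,\ \pr na\ne0\}.
\]
Thus $F_w(n)>t$ if and only if $n$ annihilates $L_w(t)$. Let $E\subset N\setminus\{0\}$ be a finite set which contains a basis of $S^\perp$ for every $S\subset A$, and define
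\[
\Phi:N_\R\to\R^E,\qquad \Phi(w)=(F_w(n))_{n\in E}.
\]
This map is Lipschitz and positively homogeneous. When two germs have the same lattice $M$ we use the same set $E$ for both. Since $L_w(t)$ is the annihilator of $\{n\in E\mid F_w(n)>t\}$, we have then
\begin{equation}\label{eq:PhiL}
\Phi(w)=\Phi'(w')\iff L_w=L'_{w'} .
\end{equation}
Notice also that if $x_j\in T$ tends to a point of $O_\f$, then
\begin{equation}\label{eq:orbit}
\spn\f=\{n\in E\mid F_{\Log x_j}(n)\to\infty\}^\perp .
\end{equation}

The map $\Phi$ need not be injective. The following substitute is essential.

\begin{Lem}\label{lem:connected}
On each chamber $\Phi$ is the restriction of an injective linear map. For every connected set $Z\subset N_\R$ we have $\diam Z\lesssim\diam\Phi(Z)$.
\end{Lem}

\begin{proof}
Linearity is clear. Let $a_1,\dots,a_d$ be the basis of the chamber. Choose $n_k\in E$ which annihilates $a_1,\dots,a_{k-1}$ but not $a_k$. Then $F_w(n_k)=\pr w{a_k}$ on the chamber, which proves injectivity. So $\diam(Z\cap\tau)\lesssim\diam\Phi(Z)$ for each chamber $\tau$. These sets form a finite closed cover of the connected set $Z$, hence $\diam Z$ is at most the sum of their diameters.
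\end{proof}

\begin{Lem}\label{lem:loops}
Let $x\in T$, $w=\Log x$ and $n\in E$. Every loop in $T$ through $x$ with homology class $n$ has length at least $e^{-F_w(n)}$. The orbit $Kx$ contains such a loop of length $\lesssim e^{-F_w(n)}$.
\end{Lem}

\begin{proof}
If $\pr na\neq0$, the coordinate of index $a$ winds around $0$ along the loop, so the length is at least $|x^a|$. The loop $\theta\mapsto e^{i\theta n}x$ has length $2\pi\|n\|_w$.
\end{proof}

\section{The classification}\label{sec:class}

\begin{The}\label{th:main}
Let $X$ and $X'$ be toric germs. There is an inner equivalence $(X,\partial X,0)\to(X',\partial X',0)$ if and only if there are a lattice isomorphism $g:M\to M'$ and a homeomorphism $\psi:\s\to\s'$ such that:
\begin{enumerate}[label=(\alph*)]
\item\label{c:a} $L'_{\psi(w)}(t)=g(L_w(t))$ for all $w\in\s$ and $t\in\R$;
\item\label{c:b} $g$ maps the set of lattices $\{M_\f\}$ onto the set $\{M'_{\f'}\}$.
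\end{enumerate}
In this case $\psi$ is piecewise linear. The equivalence may be chosen to be a semialgebraic homeomorphism $h:X_1\to X_1'$, equivariant for the compact tori and such that $\rho'\circ h=\rho$.
\end{The}

\subsection{Necessity of the conditions}
Let $h$ be an inner equivalence of pairs. Choose $0<\eta<\delta<\varepsilon<1$ such that $h$ and $h^{-1}$ are defined on $X_\varepsilon$ and $X'_\varepsilon$, and
\[
h(X_\delta)\subset X'_\varepsilon,\quad h^{-1}(X'_\delta)\subset X_\varepsilon,\quad h(X_\eta)\subset X'_\delta,\quad h^{-1}(X'_\eta)\subset X_\delta .
\]
The maps $h:T_\varepsilon\to T'$ and $h^{-1}:T'_\varepsilon\to T$ induce inverse isomorphisms between $N$ and $N'$. We use them to identify $N=N'$ and $M=M'$, so that $g$ is the identity.

\smallskip
\emph{Step 1.} Apply $h$ to the short loops through $x\in T_\delta$ given by Lemma \ref{lem:loops}, and $h^{-1}$ to those through $h(x)$. The lower bound in the same lemma gives
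\begin{equation}\label{eq:bounded}
|\Phi'(\Log h(x))-\Phi(\Log x)|\lesssim1\qquad\text{for }x\in T_\delta .
\end{equation}
Let $x,y\in T_\delta$. The preimage by $\Log$ of the segment $[\Log x,\Log y]$ is a connected subset of $T_\delta$. Let $Z$ be its image by $\Log\circ h$. By \eqref{eq:bounded} we have $\diam\Phi'(Z)\lesssim|\Log x-\Log y|+1$. Lemma \ref{lem:connected} yields
\begin{equation}\label{eq:coarse}
|\Log h(x)-\Log h(y)|\lesssim|\Log x-\Log y|+1 .
\end{equation}
The same estimates hold for $h^{-1}$ on $T'_\delta$.

\smallskip
\emph{Step 2.} Fix $u\in W_\eta$ and $u'\in W'_\eta$. For $s\ge1$, $w\in\s$ and $w'\in\s'$ set
\[
\psi_s(w)=\tfrac1s\Log h(e^{-u-sw}),\qquad \psi'_s(w')=\tfrac1s\Log h^{-1}(e^{-u'-sw'}).
\]
We have $\psi_s(0)\to0$, and $|\psi_s(w)-\psi_s(v)|\lesssim|w-v|+1/s$ by \eqref{eq:coarse}. The same holds for $\psi'_s$. By a diagonal argument on countable dense subsets, along some sequence $s\to\infty$ these maps converge pointwise to Lipschitz maps $\psi:\s\to\s'$ and $\psi':\s'\to\s$. Dividing \eqref{eq:bounded} by $s$ gives $\Phi'\circ\psi=\Phi$.

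Fix $w\in\s$. The points $h(e^{-u-sw})$ and $e^{-u'-s\psi(w)}$ belong to $T'_\delta$, and their images by $\Log$ differ by $o(s)$ along our sequence. Apply \eqref{eq:coarse} for $h^{-1}$ to these points and divide by $s$. We get $\psi'(\psi(w))=w$. By symmetry $\psi$ is a homeomorphism, and \ref{c:a} follows from \eqref{eq:PhiL}.

\smallskip
\emph{Step 3.} Every orbit meets $X_\eta$. By \eqref{eq:orbit} and \eqref{eq:bounded}, $h$ maps $O_\f\cap X_\eta$ into the orbit of a face $\f'$ with $\spn\f'=\spn\f$. A face is determined by its span. Arguing also with $h^{-1}$, we see that $\f\mapsto\f'$ is a bijection which preserves inclusions. Hence $h(U_\f\cap X_\eta)\subset U'_{\f'}$.

Let $m\in M'_{\f'}$ and $x\in T_\eta$. The monomial of exponent $m$ is invertible on $U'_{\f'}$. The map $K\to\C^*$ given by $k\mapsto h(kx)^m$ has class $m\in M=H^1(K,\Z)$. Moving $x$ along $e^{-sn_\f}x$, we see that it is homotopic to $k\mapsto h(k\pi_\f(x))^m$. This last map factors through $\operatorname{Hom}(M_\f,S^1)$, so $m\in M_\f$. By symmetry $M_\f=M'_{\f'}$, which proves \ref{c:b}.

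\subsection{Sufficiency of the conditions}\label{sec:suff}
We identify $M$ with $M'$ by $g$. Then $\Phi'\circ\psi=\Phi$.

\smallskip
\emph{Step 1: $\psi$ is piecewise linear.} Consider the rational cones $\Phi(\s\cap\tau_1\cap\tau_2)$, where $\tau_1,\tau_2$ are chambers, possibly equal, and the analogous cones for $X'$. Choose a rational fan in $\R^E$ such that each of them is a union of cones of the fan. Let $\theta$ be the relative interior of a cone of this fan. By Lemma \ref{lem:connected}, the set $\s\cap\Phi^{-1}(\theta)$ is the union of the images of finitely many linear sections of $\Phi$ over $\theta$. By the choice of the fan, two of these images are equal or disjoint. So they are the connected components of $\s\cap\Phi^{-1}(\theta)$. The same holds for $\Phi'$. Since $\psi$ maps components to components and commutes with the projections to $\theta$, it is linear and rational on each of them.

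Thus $\s$ is a finite union of $d$-dimensional cones $P$ such that $\psi$ agrees on $P$ with a linear isomorphism $\psi_P$, and each of $P$ and $\psi(P)$ lies in a chamber.

\smallskip
\emph{Step 2: the map on the torus.} Define
\[
h:T_1\to T'_1,\qquad h(e^{-w}k)=e^{-\psi(w)}k .
\]
This is a $K$-equivariant semialgebraic homeomorphism. We have $\rho'\circ h=\rho$, because $\rho=e^{-t_1}$.

Let $(a_k)$ and $(a'_k)$ be the bases of chambers containing $P$ and $\psi(P)$. For $w\in P$ both are adapted to $L_w=L'_{\psi(w)}$. Lemma \ref{lem:norm}, applied to the basis $(a_k)$ for both germs, gives $\|\xi\|'_{\psi(w)}\asymp\|\xi\|_w$. Moreover
\[
\pr{\psi(w)}{a_k'}=t_k(w)=\pr w{a_k}\quad\text{on }P,
\]
so $\pr{\psi_P(\xi)}{a'_k}=\pr\xi{a_k}$ for all $\xi$. The same lemma gives $\|\psi_P(\xi)\|'_{\psi(w)}\asymp\|\xi\|_w$. By \eqref{eq:speed}, the maps $h$ and $h^{-1}$ multiply the lengths of smooth paths in the tori by at most a constant.

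\smallskip
\emph{Step 3: extension to the boundary.} Suppose that $x_j=e^{-w_j}k_j\in T_1$ tends to a point of $O_\f\cap X_1$. Along the segment $[w_j,w_l]$ each function $e^{-\pr wa}$ is monotone. So the corresponding path in $T_1$ has length at most $\sum_{a}\bigl||x_j^a|-|x_l^a|\bigr|$. By Step 2 the sequence $f'(e^{-\psi(w_j)})$ is Cauchy. Every element of $\Lambda'$ is a nonnegative combination of $A'$, hence $e^{-\psi(w_j)}$ converges in $X'$. By \eqref{eq:orbit} its limit lies in an orbit $O'_{\f'}$ with $\spn\f'=\spn\f$. Then \ref{c:b} gives $M'_{\f'}=M_\f$.

Now $k_j$ converges on $M_\f$. Therefore $h(x_j)^m$ converges for $m\in\Lambda'\cap\f'$, and it tends to $0$ for the other $m\in\Lambda'$. So $h(x_j)$ converges. It follows that $h$ extends continuously to $X_1$. The same holds for $h^{-1}$, and we obtain a semialgebraic homeomorphism $h:X_1\to X'_1$ which respects the boundaries.

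\smallskip
\emph{Step 4: lengths of arbitrary paths.} Put $H=f'\circ h$. Let $\gamma:[0,1]\to O_\f\cap X_1$ be a smooth path and let $\tilde\gamma$ be a smooth lift to $T$ by $\pi_\f$. For large $s$ the paths $e^{-sn_\f}\tilde\gamma$ lie in $T_1$. They converge to $\gamma$, and their lengths converge to that of $\gamma$. By Steps 2 and 3,
\begin{equation}\label{eq:stratum}
|H(\gamma(1))-H(\gamma(0))|\lesssim\operatorname{length}(\gamma).
\end{equation}

Let $p\in O_\f\cap X_1$ and let $x\in T$ be close to $p$. The path $e^{-sn_\f}x$ from $x$ to $\pi_\f(x)$ has length at most $\sum_{a\notin\f}|x^a|\lesssim|f(x)-f(p)|$. The restriction of $f$ to $O_\f$ is an immersion, since $A\cap\f$ spans $\spn\f$. So $\pi_\f(x)$ is joined to $p$ in $O_\f\cap X_1$ by a smooth path of length at most $2|f(\pi_\f(x))-f(p)|$. From Step 2 and \eqref{eq:stratum} we get
\begin{equation}\label{eq:pointwise}
|H(x)-H(p)|\le C\,|f(x)-f(p)|,
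\end{equation}
where $C$ does not depend on $p$. By continuity this holds for all $x$ in a neighborhood of $p$ in $X$.

Given any path in $X_1$, by compactness we can divide it into finitely many arcs, on each of which \eqref{eq:pointwise} applies to the two endpoints. So the distance between the images by $H$ of its endpoints is at most $C$ times its length. Applying this to all subpaths shows that $h$ multiplies lengths by at most $C$. The same argument applies to $h^{-1}$. This proves Theorem \ref{th:main}. \qed

\begin{Rem}
The criterion can be checked in finitely many steps. By \ref{c:b}, $g$ sends the generators of the lattices of the rays of $\s^\vee$ to those of $\s'^\vee$, up to sign. This leaves finitely many choices of $g$. For each of them Step 1 of Section \ref{sec:suff} leaves finitely many choices of $\psi$.
\end{Rem}

\begin{Exam}\label{ex:surface}
Let $d=2$, and let $v_0,\dots,v_r$ be the successive vertices of the Newton polygon $\operatorname{conv}(A)+\s^\vee$. In the interior of the normal cone of $v_j$ the first nonzero term of $L_w$ is $\R v_j$. If $j=0$ or $j=r$, the ratio $t_2/t_1$ runs once from $1$ to $\infty$ on this cone. Otherwise it rises from $1$ to
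\[
q_j=\min\{q\mid qv_j\in\operatorname{conv}(A\setminus\R v_j)\}
\]
and then returns to $1$. So the pair $(X,\partial X)$ is classified by the sequence of rational lines $\R v_j$ in $M_\R$, the numbers $q_j$ and the lattices of the two rays, up to lattice isomorphism and reversal of the order. For $xy=z^n$ with $n\ge3$ there is one such number, $q_1=n/2$.
\end{Exam}

\section{Fast loops and conical germs}\label{sec:loops}

\begin{Defi}
A germ \emph{has no fast loops} if there is a constant $C$ such that every loop of length $\ell$ in a small neighborhood of $0$ is null-homotopic in the inner ball of radius $C\ell$ about its base point.
\end{Defi}

This property is invariant under inner equivalences. It holds for $\C^d$. It holds also for the metric cone over a compact Riemannian manifold: a loop which is short compared with its distance to the vertex lies in an almost Euclidean ball, and any other loop can be contracted radially.

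We take $\{\rho=1/2\}$ as the \emph{link} of $X$. Flowing by $e^{-sn}$, for $n$ in the interior of $\s$, gives a bi-Lipschitz homeomorphism from it to the link cut out by a Euclidean sphere.

\begin{Defi}
A toric germ is \emph{facial} if every subspace $L_w(t)$, for $w\in\s$ and $t\in\R$, is the span of a face of $\s^\vee$.
\end{Defi}

\begin{Lem}\label{lem:facial}
If $X$ is facial, then $w\mapsto L_w$ is a bijection from $\s$ onto the set of filtrations of $M_\R$ by spans of faces of $\s^\vee$ with nonnegative jumps. If all the jumps of $L_{w_0}$ are $1$, then $w_0\geq1$ on $A$, and every ray of $\s^\vee$ contains some $a\in A$ with $\pr{w_0}a=1$.
\end{Lem}

\begin{proof}
For a complete flag of faces $\fl=(\f_0\subset\dots\subset\f_d)$ set
\[
u_k(w)=\min\{\pr wa\mid a\in A\cap\f_k\setminus\f_{k-1}\},\qquad k=1,\dots,d .
\]
All these elements $a$ lie on one side of $\spn\f_{k-1}$ in $\spn\f_k$. Hence, once $w$ is fixed on $\spn\f_{k-1}$, the function $u_k$ is a strictly monotone surjective function of the remaining parameter of $w$ on $\spn\f_k$. So $u=(u_1,\dots,u_d):N_\R\to\R^d$ is a piecewise linear homeomorphism. Let
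\[
R_\fl=\{w\mid 0\le u_1(w)\le\dots\le u_d(w)\}\subset\s .
\]
For $w\in R_\fl$ we have $L_w(t)=\spn\f_k$, where $k$ is the number of indices $j$ with $u_j(w)\le t$. Thus $R_\fl$ is mapped bijectively onto the set of filtrations with nonnegative jumps whose terms are spanned by members of $\fl$. This proves surjectivity.

If $w\in\s$ takes distinct values on $A$, then $L_w$ has distinct jumps. Since $X$ is facial, $L_w$ defines a complete flag $\fl$ of faces, and $w\in R_\fl$. Such $w$ are dense, so the closed sets $R_\fl$ cover $\s$.

Let $0<k<d$, and let $\fl^*$ be the other complete flag which differs from $\fl$ only at the index $k$. We claim that if $w\in R_\fl$ and $u_k(w)=u_{k+1}(w)$, then $w\in R_{\fl^*}$. Indeed, $w$ is a limit of weights $v$ which take distinct values on $A$ and at which
\[
0<u_1<\dots<u_{k-1}<u_{k+1}<u_k<u_{k+2}<\dots<u_d .
\]
For $j\ne k$ the term of dimension $j$ of $L_v$ is $\spn\f_j$. The term of dimension $k$ contains an element of $\f_{k+1}\setminus\f_k$. So the flag of $v$ is $\fl^*$ and $v\in R_{\fl^*}$. The claim follows.

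Any two complete flags of faces which contain a given chain are connected by changing, one at a time, faces outside the chain. By the claim, $w$ belongs to $R_\fl$ for \emph{every} flag $\fl$ which refines $L_w$. This proves injectivity. It shows also that $w_0$ belongs to all the $R_\fl$, which gives the last assertion.
\end{proof}

\begin{Pro}\label{pro:facial}
Let $X$ and $X'$ be facial. Then $(X,\partial X)$ and $(X',\partial X')$ are inner equivalent if and only if some isomorphism $M\to M'$ satisfies condition \ref{c:b} of Theorem \ref{th:main}. In this case there is an equivalence $h:X_1\to X'_1$ with $\rho'\circ h=\rho$.
\end{Pro}

\begin{proof}
Identify $M$ and $M'$ by such an isomorphism. The faces of the two cones have the same spans. By Lemmas \ref{lem:connected} and \ref{lem:facial}, the maps $\Phi|_\s$ and $\Phi'|_{\s'}$ are proper and injective, and have the same image. We apply Theorem \ref{th:main} with $\psi=(\Phi'|_{\s'})^{-1}\circ\Phi$.
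\end{proof}

\begin{The}\label{th:conical}
For a toric germ $X$ consider the following conditions:
\begin{enumerate}[label=(\roman*)]
\item\label{i} $X$ has no fast loops;
\item\label{ii} $X$ is facial;
\item\label{iii} $X$ is metrically conical.
\end{enumerate}
Then \ref{i} and \ref{ii} are equivalent, and they imply \ref{iii}. If $A$ generates $\Lambda$ and $X\setminus\{0\}$ is smooth, the three conditions are equivalent.
\end{The}

\begin{proof}
\ref{i} $\Rightarrow$ \ref{ii}. Suppose that $L=L_w(t)$ is not the span of a face. After slightly increasing $t$ and moving $w$, we may assume that $w$ is interior to $\s$. Let $A_0$ be the set of elements of $A$ of weight at most $t$. The others have weight at least some $t^*>t$. Let $\f$ be the smallest face containing $A_0$. Since $L\subsetneq\spn\f$, there are $n\in E\cap L^\perp$ and $m\in M_\f$ with $\pr nm\ne0$.

The points $x_s=e^{-sw}$ tend to $0$. By Lemma \ref{lem:loops} there is a loop through $x_s$ of class $n$ and of length $\lesssim e^{-st^*}$. On the open ball of radius $e^{-st}$ about $x_s$ no coordinate with index in $A_0$ vanishes. So this ball lies in $U_\f$. The monomial of exponent $m$ is invertible there, and its winding number along the loop is $\pr nm$. Hence the loop is not null-homotopic in the ball. As $s\to\infty$ this contradicts \ref{i}.

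\ref{ii} $\Rightarrow$ \ref{i}. Take a loop of length $\ell>0$ near $0$. Joining its base point to the torus by a very short path, we may assume that it is based at $x=e^{-w}k\in T_1$. Let $\f$ be the face whose span is that of $\{a\in A\mid|x^a|\ge2\ell\}$. The loop lies in $U_\f$, and $|y^a|\le3\ell$ at each of its points $y$, for $a\in A\setminus\f$. The deformation onto $O_\f$ moves it along paths of length $\lesssim\ell$.

Let $a_1,\dots,a_d$ be the basis of a chamber containing $w$, and let $r=\dim\f$. For $j\le r$ we have $|y^{a_j}/x^{a_j}-1|\le\ell/|x^{a_j}|\le1/2$. Taking logarithms, we can write $\pi_\f(y)=\pi_\f(x)\exp\xi(y)$, where $\xi(y)$ describes a closed loop in $\operatorname{Hom}(M_\f,\C)$ and
\[
|\pr{\xi(y)}{a_j}|\lesssim\ell/|x^{a_j}|\qquad\text{for }j\le r .
\]
Each $a\in A\cap\f$ is a combination of those $a_j$, $j\le r$, with $|x^{a_j}|\ge|x^a|$. Hence $|\pr{\xi(y)}a|\lesssim1$ and $|x^a|\,|\pr{\xi(y)}a|\lesssim\ell$. So the homotopy $\pi_\f(x)\exp(s\xi(y))$, for $0\le s\le1$, contracts the loop along paths of length $\lesssim\ell$.

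\ref{ii} $\Rightarrow$ \ref{iii}. Let $w_0$ be as in Lemma \ref{lem:facial}. The set
\[
B=\{a\in A\mid\pr{w_0}a=1\}
\]
generates $\s^\vee$. Let $X'$ be the toric germ defined by $\Lambda$ and $B$. For $w\in\s$ and $s$ large we have $L'_w(t)=L_{w+sw_0}(t+s)$ for all $t$. So $X'$ is facial. By Proposition \ref{pro:facial} there is an inner equivalence $X_1\to X'_1$ which maps link to link.

The group $\R_{>0}$ acts on $X'$ by $z\mapsto r^{w_0}z$, and $f'(r^{w_0}z)=rf'(z)$. A path $r(s)^{w_0}z(s)$, with $z(s)$ in the link, has therefore speed $\asymp|\dot r|+r|\dot z|$, where $|\dot z|$ is the speed of $z$. Thus $X'$ is metrically conical, and so is $X$.

Finally, if $A$ generates $\Lambda$ and $X\setminus\{0\}$ is smooth, the link is bi-Lipschitz to a compact Riemannian manifold. Then \ref{iii} implies \ref{i}.
\end{proof}

\section{Applications}\label{sec:app}

From now on $A$ generates $\Lambda$, so that $X$ has its usual inner metric. A lattice polytope is \emph{smooth} if the primitive edge vectors at each vertex form a basis of the lattice parallel to it. Such polytopes correspond to smooth projective toric varieties with an ample line bundle. The case $d=2$ of the next result is due to Birbrair, Fernandes and Neumann \cite{BFN}.

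\begin{Cor}\label{cor:normal}
Let $X$ be a normal toric germ of dimension $d\geq2$ with an isolated singularity. Then $X$ is metrically conical if and only if $\s^\vee$ is the cone over a smooth lattice polytope in a hyperplane $\{w_0=1\}$ with $w_0\in N$. Equivalently, $X$ is the normal affine cone over a polarized smooth projective toric variety.
\end{Cor}

\begin{proof}
If $X$ is metrically conical, it is facial. By Lemma \ref{lem:facial} there is $w_0\in\s$ with $w_0\ge1$ on $\Lambda\setminus\{0\}$ and $w_0=1$ at the primitive generator of every ray of $\s^\vee$. So $P=\s^\vee\cap\{w_0=1\}$ is a lattice polytope.

Let $v$ be a vertex of $P$. Since the singularity is isolated, the image of $\s^\vee$ modulo $\R v$ is generated by a basis $\bar e_1,\dots,\bar e_{d-1}$ of $M/\Z v$. Each $\bar e_i$ corresponds to an edge $[v,v_i]$ of $P$. Choose the lift $e_i\in M$ of $\bar e_i$ such that $e_i$ lies in the cone generated by $v$ and $v_i$, while $e_i-v$ does not. Then $v_i=\alpha e_i-\beta v$ for some integers $0\le\beta<\alpha$, and
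\[
1=\pr{w_0}{v_i}=\alpha\pr{w_0}{e_i}-\beta\ge\alpha-\beta\ge1 .
\]
Hence $\pr{w_0}{e_i}=1$. As $v,e_1,\dots,e_{d-1}$ is a basis of $M$, we get $w_0\in N$, and the edge vectors $e_i-v$ form a basis of $M\cap w_0^\perp$.

Conversely, let $P$ be such a polytope and $B=P\cap M\subset A$. On the open set $\{x^v\neq0\}$ the monomials of $v$ and of its neighboring lattice points on the edges are coordinates. So the map $f_B$ defined by $B$ is an immersion on $X\setminus\{0\}$. It is homogeneous of degree one for $w_0$, and the other coordinates of $f$ have higher degree. By homogeneity and compactness of the link, $|df|\asymp|df_B|$ near $0$. The metric defined by $f_B$ is the cone over a compact Riemannian manifold. So $X$ has no fast loops, and Theorem \ref{th:conical} applies.
\end{proof}

A complex germ which is bi-Lipschitz to $\C^d$ for the outer distance is smooth \cite{Sa}. For the inner distance there are many singular examples, and we can list the toric ones.

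\begin{Cor}\label{cor:regular}
A toric germ $X$ is inner equivalent to $(\C^d,0)$ if and only if it is facial, the cone $\s$ is regular, and $M_\f=M\cap\spn\f$ for every face $\f$.
\end{Cor}

\begin{proof}
The germ $\C^d$ is facial, so the conditions are sufficient by Proposition \ref{pro:facial}.

Conversely, suppose that $X$ is inner equivalent to $\C^d$. It is facial by Theorem \ref{th:conical}, and it is a topological manifold near $0$. Since $\partial X$ has real codimension two, it does not disconnect $X$ locally. So $X$ has one branch at every point near $0$. The number of branches along $O_\f$ is the index of $M_\f$ in $M\cap\spn\f$. This gives the last condition, and shows that the normalization map is a homeomorphism.

Suppose that $\s$ has a minimal non-regular face, of dimension $k\ge2$. Along the corresponding orbit $X$ is locally homeomorphic to $\C^{d-k}\times Y$, where $Y$ is a normal affine toric variety with an isolated singular point. Its class group $\operatorname{Cl}(Y)$ is nonzero. By the quotient construction \cite[Chapter 5]{CLS}, $Y\setminus\{0\}$ is the quotient, by a free action of $G=\operatorname{Hom}(\operatorname{Cl}(Y),\C^*)$, of the complement in an affine space of a union of subspaces of codimension at least two. This complement is $2$-connected, hence
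\[
H^2(Y\setminus\{0\},\Z)=H^2(BG,\Z)=\operatorname{Cl}(Y)\ne0 .
\]
So the link of $Y$, which has dimension $2k-1\ge3$, is not a homology sphere. Then $X$ is not a homology manifold, a contradiction.
\end{proof}

\begin{Exam}
Let $X$ be the quasi-ordinary hypersurface
\[
z^n=x_1^{b_1}\cdots x_d^{b_d},
\]
where $d\geq2$, the $b_i$ are positive and $\gcd(n,b_1,\dots,b_d)=1$. Here $A=\{e_1,\dots,e_d,\lambda\}$ with $\lambda=\frac1n\sum b_ie_i$. A subspace $L_w(t)$ fails to be the span of a face exactly when it contains $\lambda$ and misses two of the $e_i$. This happens for some $w\in\s$ and some $t$ if and only if the inequality $\pr w\lambda<\min(w_i,w_j)$ has a solution in $\s$ for some $i\ne j$. Therefore $X$ has no fast loops if and only if
\[
b_i+b_j\ge n\qquad\text{for all }i\ne j .
\]
If moreover each $b_i$ is prime to $n$, all the lattices $M_\f$ are saturated. The normalization of $X$ is then a cyclic quotient singularity homeomorphic to $X$. By Proposition \ref{pro:facial}, $X$ is inner equivalent to this quotient with the metric pulled back by $(x_1,\dots,x_d)$.

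The hypersurface $z^3=x_1x_2x_3$ is homogeneous, hence metrically conical, but it has fast loops. So the smoothness of $X\setminus\{0\}$ cannot be dropped from the last assertion of Theorem \ref{th:conical}.
\end{Exam}

\begin{thebibliography}{BBGM17}

\bibitem[BBGM17]{BBGM} A. Belotto da Silva, E. Bierstone, V. Grandjean and P. Milman, \emph{Resolution of singularities of the cotangent sheaf of a singular variety}, Adv. Math. \textbf{307} (2017).

\bibitem[BCG26]{BCG} F. Bernard, E. Ch\'avez-Mart\'inez and A. E. Giles Flores, \emph{Lipschitz saturation of toric singularities in any dimension}, arXiv:2604.03164.

\bibitem[BF08]{BF} L. Birbrair and A. Fernandes, \emph{Inner metric geometry of complex algebraic surfaces with isolated singularities}, Comm. Pure Appl. Math. \textbf{61} (2008).

\bibitem[BFGO14]{BFGO} L. Birbrair, A. Fernandes, V. Grandjean and D. O'Shea, \emph{Choking horns in Lipschitz geometry of complex algebraic varieties}, J. Geom. Anal. \textbf{24} (2014).

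\bibitem[BFN08]{BFN} L. Birbrair, A. Fernandes and W. D. Neumann, \emph{Bi-Lipschitz geometry of weighted homogeneous surface singularities}, Math. Ann. \textbf{342} (2008).

\bibitem[BNP14]{BNP} L. Birbrair, W. D. Neumann and A. Pichon, \emph{The thick-thin decomposition and the bilipschitz classification of normal surface singularities}, Acta Math. \textbf{212} (2014).

\bibitem[Ch26]{Ch} Y. Cherik, \emph{Inner Lipschitz geometry of complex surface germs with non-isolated singularities: a complete classification}, arXiv:2606.15941.

\bibitem[CG12]{CG} H. Cobo Pablos and P. D. Gonz\'alez P\'erez, \emph{Motivic Poincar\'e series, toric singularities and logarithmic Jacobian ideals}, J. Algebraic Geom. \textbf{21} (2012).

\bibitem[CLS11]{CLS} D. Cox, J. Little and H. Schenck, \emph{Toric varieties}, Graduate Studies in Mathematics 124, Amer. Math. Soc., 2011.

\bibitem[GT14]{GT} P. D. Gonz\'alez P\'erez and B. Teissier, \emph{Toric geometry and the Semple--Nash modification}, RACSAM \textbf{108} (2014).

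\bibitem[HP85]{HP} W.-C. Hsiang and V. Pati, \emph{$L^2$-cohomology of normal algebraic surfaces I}, Invent. Math. \textbf{81} (1985).

\bibitem[KM]{KM} D. Kerner and R. Mendes, \emph{Detecting fast vanishing loops in complex-analytic germs}, preprint.

\bibitem[Mo85]{Mo} T. Mostowski, \emph{Lipschitz equisingularity}, Dissertationes Math. \textbf{243} (1985).

\bibitem[Sa16]{Sa} J. E. Sampaio, \emph{Bi-Lipschitz homeomorphic subanalytic sets have bi-Lipschitz homeomorphic tangent cones}, Selecta Math. \textbf{22} (2016).

\end{thebibliography}

\end{document}
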